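\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Finite free energy solutions of polymeric flows]{Global weak solutions with finite free energy for kinetic models of polymeric flows}
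\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Navier--Stokes--Fokker--Planck system for dilute polymers without centre-of-mass diffusion. For the FENE model we construct global weak solutions for data of finite free energy. This removes the $L\log^2L$ hypothesis from Masmoudi's theorem. The result holds for every smooth finitely extensible potential, for bead-spring chains and for unbounded polymer densities. On the torus of dimension $D=2,3$ we also treat infinitely extensible springs whose potential grows like $|R|^p$ with $p>D$, although no $L^2$ bound on the stress is then available. The proof shows that the Young measure of the velocity gradient histories along a particle path is a Dirac mass. In dimension two the condition $p>2$ is sharp for our compactness theorem, which fails for Hookean springs.
\end{abstract}

\maketitle

\section{Introduction}

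In kinetic models of dilute polymer solutions a molecule is represented by beads joined by springs \cite{BCAH}. The distribution of the spring vectors solves a Fokker--Planck equation driven by the velocity gradient, and it acts on the fluid through an elastic stress. The free energy of the system decreases. One therefore expects an analogue of Leray's theorem, namely a global weak solution for each datum of finite free energy.

For strong solutions, which are local in time or close to equilibrium, we refer to \cite{Ren,M08}. Global weak solutions were obtained by Lions and Masmoudi for co-rotational models \cite{LM00,LM07}. When diffusion in the space variable is added, Barrett and S\"uli constructed them for finitely extensible chains \cite{BS1}, for superquadratic potentials \cite{BS2} and for Hookean dumbbells in dimension two \cite{BS3}. Generalized solutions of the diffusive Hookean model, with a defect in the stress, are studied in \cite{BS3,DS}.

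The work closest to ours is that of Masmoudi \cite{M13}, who treated the full FENE dumbbell model without diffusion in space (see \cite{M11} for macroscopic models). Besides finite free energy, he assumes a bounded polymer density and an $L\log^2L$ bound on the initial distribution. He asks whether this last bound can be dropped. He also identifies the lack of an $L^2$ bound on the stress as the main obstacle for Hookean springs. Recently Peng \cite{Peng} solved the Fokker--Planck equation along particle paths in order to add internal states to Masmoudi's solutions, and proved strong compactness under the assumption that the viscous dissipation has no defect.

Here we answer Masmoudi's question, and we go below the $L^2$ threshold for the stress. To our knowledge these are the first large-data weak solutions of the full kinetic model for infinitely extensible springs without diffusion in space.

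\subsection{The model}
A chain of $K\ge1$ springs in $\R^D$ is a matrix $R$ in an open set $B\subset\R^{D\times K}$. Given a potential $U\in C^\infty(B)$ with $e^{-U}\in L^1(B)$, let $\psi_\infty=e^{-U}/\int_Be^{-U}$. The system is
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla\pi=\dv(\tau(\psi)+g),\qquad \dv u=0,\\
&\partial_t\psi+u\cdot\nabla\psi=\dv_R\big[-\nabla u\,R\,\psi+\nabla_R\psi+\psi\nabla U\big],\\
&\tau(\psi)=\int_B(\nabla_R\psi+\psi\nabla U)R^T\,dR ,
\end{aligned}\right.
\end{equation}
for $x\in\Omega$, with $u=0$ on $\partial\Omega$ and no flux through $\partial B$. Here $\nu>0$ and $\dv g$ is a given force. Our conventions are $(\nabla u)_{ij}=\partial_ju_i$, $(\dv\tau)_i=\partial_j\tau_{ij}$ and $\jb R=(1+|R|^2)^{1/2}$. For $0\le\phi\in L^1(B)$ we set
\[
\rho=\int_B\phi,\qquad
\cH(\phi)=\int_B\phi\log\frac{\phi}{\rho\psi_\infty}\ge0,\qquad
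\cI(\phi)=4\int_B\psi_\infty\Big|\nabla_R\sqrt{\frac{\phi}{\psi_\infty}}\Big|^2 .
\]

The FENE dumbbell corresponds to $K=1$, $B=\{|R|<1\}$ and $U=-k\log(1-|R|^2)$, $k>0$. If $\cI(\phi)<\infty$, our stress is then the usual one up to a pressure:
\begin{equation}\label{kramers}
\tau(\phi)=\int_B\phi\,\nabla U\,R^T\,dR-K\rho\,\Id .
\end{equation}
To see this, integrate by parts on $\{|R|<r\}$. The boundary term has nonnegative trace, so $\phi/(1-|R|)$ is integrable. Hence the boundary term tends to zero along a sequence $r\to1$. The same argument applies to FENE chains. A Rouse matrix $\mathsf A$ in the diffusion is removed by the substitution $R\mapsto R\mathsf A^{-1/2}$, which changes neither the drift $\nabla u\,R$ nor the form of $\tau$.

\section{Statement of the results}

Let $\rho_0=\int_B\psi_0\,dR$. We work under one of two sets of assumptions.
\begin{itemize}
\item[(F)] \emph{Finite extensibility.} $B$ is bounded, $D\ge2$, $\Omega$ is $\T^D$ or any open subset of $\R^D$, and $\rho_0\in L^2(\Omega)+L^\infty(\Omega)$.
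\item[(P)] \emph{Polynomial growth.} $B=\R^{D\times K}$, $D\in\{2,3\}$, $\Omega=\T^D$, $\rho_0\in L^\infty(\Omega)$, and for some $p>D$ and $c,C>0$,
\[
\nabla^2U\ge-C\,\Id,\qquad |\nabla^2U|\le C\jb R^{p-2},\qquad R\cdot\nabla U\ge c|R|^p-C .
\]
\end{itemize}
In case (P) formula \eqref{kramers} holds, and we add a constant to $U$ so that it is comparable to $\jb R^p$. We denote by $L^2_\sigma$ and $V$ the closures in $L^2$ and in $H^1$ of the divergence free fields in $C_c^\infty(\Omega)$.

\begin{theo}\label{main}
Assume {\rm(F)} or {\rm(P)}. Let $u_0\in L^2_\sigma$, $g\in L^2_{loc}([0,\infty);L^2(\Omega))$ and $\psi_0\ge0$, with
\[
\int_\Omega\cH(\psi_0)\,dx<\infty .
\]
Then \eqref{sys} has a global weak solution with these data. It satisfies $\psi\ge0$, $u\in C_w([0,T];L^2_\sigma)\cap L^2(0,T;V)$ for all $T$, and, for every $t\ge0$,
\begin{equation}\label{free}
\int\Big(\frac{|u|^2}2+\cH(\psi)\Big)(t)+\int_0^t\!\!\int\big(\nu|\nabla u|^2+\cI(\psi)+g:\nabla u\big)\le\int\Big(\frac{|u_0|^2}2+\cH(\psi_0)\Big).
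\end{equation}
\end{theo}

The momentum equation is tested against divergence free fields with compact support in $\Omega$. The Fokker--Planck equation, with its initial and boundary conditions, means that
\begin{equation}\label{weakFP}
\iiint\Big[\psi(\partial_t\varphi+u\cdot\nabla\varphi)+(\nabla u\,R\psi-\nabla_R\psi-\psi\nabla U)\cdot\nabla_R\varphi\Big]+\iint\psi_0\varphi(0)=0
\end{equation}
for all $\varphi\in C_c^\infty([0,\infty)\times\overline\Omega\times\R^{D\times K})$.

Theorem \ref{main} follows from a compactness theorem for \emph{$\eps$-admissible} solutions (Definition \ref{adm}). Roughly, these solve \eqref{sys} with the coupling mollified at scale $\eps\ge0$, and they obey the natural energy inequalities.

\begin{theo}\label{comp}
Assume {\rm(F)} or {\rm(P)}. Let $0\le\eps_n\to0$, and let $(u^n,\psi^n)$ be $\eps_n$-admissible on $[0,T]$ with data $(u_0^n,\psi_0^n,g^n)$. Suppose that $\rho_0^n$ is bounded in the space given in {\rm(F)} or {\rm(P)}, and that
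\[
u_0^n\to u_0,\ \ g^n\to g\ \text{ in }L^2,\qquad
\psi_0^n\to\psi_0\ \text{ in }L^1_{loc}(\overline\Omega;L^1(B)),\qquad
\cH(\psi_0^n)\to\cH(\psi_0)\ \text{ in }L^1 .
\]
In case {\rm(P)} suppose also that $U\psi_0^n\to U\psi_0$ in $L^1$. Then, along a subsequence, $u^n\to u$ in $L^2_{loc}$, $\psi^n\to\psi$ in distributions and $\tau(\psi^n)\to\tau(\psi)$ strongly in $L^1_{loc}$. The limit is a $0$-admissible weak solution of \eqref{sys} with data $(u_0,\psi_0,g)$.
\end{theo}

\begin{theo}\label{hooke}
Theorem \ref{comp} fails on $\T^2$ for the Hookean potential $U=1+|R|^2/2$, $K=1$. There are smooth solutions of \eqref{sys} whose data satisfy all the hypotheses on the data in that theorem, and which converge to a pair that does not solve the momentum equation.
\end{theo}

\begin{rem}
1) For FENE dumbbells, the existence statement of \cite{M13} is case (F) with $g=0$ under two further hypotheses: $\rho_0\in L^\infty$, and
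\[
\int_\Omega\frac{N}{1+\sqrt N}\,dx<\infty,\qquad\text{where }N=\int_B\psi_0\log^2\frac{\psi_0}{\rho_0\psi_\infty}\,dR .
\]

2) Case (F) requires neither convexity of $U$ nor any particular behaviour at $\partial B$. The condition on $\rho_0$ makes the term $\nabla u\,\psi$ in \eqref{weakFP} locally integrable.

3) Theorem \ref{hooke} is not a non-existence result. We do not decide whether the Hookean model has global weak solutions, and we do not cover $2<p\le3$ in dimension three.
\end{rem}

Along a particle path, the stress is a function $\tau_A$ of the history $A(t)$ of the velocity gradient. A sequence of solutions generates, for each particle, a probability measure on histories $A'$ whose mean $A$ is the history of the limit. We deduce from the momentum equation that
\begin{equation}\label{key}
\E\int_0^t\Big(\nu|A'-A|^2+(A'-A):(\tau_{A'}-\tau_A)\Big)\le0 .
\end{equation}
We then show that \eqref{key} forces $A'=A$. On a short time interval, viscosity dominates the elastic response to bounded perturbations of $A$, and the entropy inequality controls the large ones.

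Several ingredients have earlier sources. In case (F), \eqref{key} is a form of the relation between defect measures found in \cite{LM00,M13}. The idea of arguing along almost every trajectory is taken from \cite{M13}. Most of Lemma \ref{FP} is standard; for FENE-type springs, the evolution with $A\in L^2$ and a relative entropy comparison appear in \cite{Peng}. Coupling and entropy comparisons for these models are also used in \cite{JLLO}. In case (P) we use a mollified local energy balance as in \cite{DR} and a splitting of the pressure as in \cite{CKN}. Identifying only the pointwise part of a product of non-dual integrability is in the spirit of \cite{BCM}.

Section \ref{prel} studies a single trajectory. Section \ref{apr} defines admissible solutions and collects their bounds. Theorems \ref{comp}, \ref{main} and \ref{hooke} are proved in Sections \ref{weak}, \ref{app} and \ref{hk} respectively.

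\section{Preliminaries}\label{prel}

Let $\X=\T^D$ if $\Omega=\T^D$, and $\X=\R^D$ otherwise. Functions on $\Omega$ are extended by zero. Let $\cA$ be the space of trace free matrix functions in $L^2(0,T)$.

\subsection{Flows and Young measures}
We recall the following facts from \cite{DL,Amb}. A divergence free field $v\in L^2(0,T;H^1(\X))$ has a unique measure preserving flow $X(t,a)$, which is a.e.\ invertible. Bounded solutions of the transport equation are constant along it. If such fields $v^n$ are bounded in $L^2H^1$ and converge to $v$ in $L^1_{loc}$, then $\sup_t|X^n-X|\to0$ locally in measure. It follows that
\begin{equation}\label{flow}
F\circ X^n\to F\circ X,\quad F\circ(X^n)^{-1}\to F\circ X^{-1}\quad\text{in }L^r((0,T)\times\X)
\end{equation}
for $F\in L^r$, $1\le r<\infty$. By duality, if $F^n\wto F$ with a uniform bound in $L^r+L^\infty$ for some $r>1$, then $F^n\circ X^n\wto F\circ X$. If $v$ vanishes outside $\Omega$, then $1_{\X\setminus\Omega}$ solves the transport equation, so $X$ preserves $\Omega$ up to null sets.

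\begin{prop}[Young measures]\label{young}
Let $a\mapsto A^n_a$ be a bounded sequence in $L^2(\X;\cA)$. There are a subsequence and probability measures $\mu_a$ on $\cA$, with expectations $\E_a$, such that the following holds for measurable functions $F^n,F$ on $\X\times\cA$.
\begin{itemize}
\item[(Y1)] Suppose $F^n,F\ge0$ and, for a.e.\ $a$, $\liminf F^n(a,A'_n)\ge F(a,A')$ whenever $A'_n\wto A'$. Then $\liminf\int F^n(a,A_a^n)\,da\ge\int\E_aF(a,A')\,da$.
\item[(Y2)] Suppose that, for a.e.\ $a$, $F^n(a,A'_n)\to F(a,A')$ whenever $A'_n\wto A'$. If the functions $F^n(a,A_a^n)$ are equi-integrable and supported in a fixed bounded set, their integrals converge to $\int\E_aF(a,A')\,da$.
\end{itemize}
\end{prop}

This is the compactness and lower semicontinuity theorem for Young measures \cite{Bal}. It is applied to the tight sequence $(A_a^n,\|A_a^n\|,1/n)$. The set $\{(A,L):\|A\|\le L\}$, with the weak topology in $A$, is a locally compact separable metrizable space.

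\subsection{The Fokker--Planck equation along a trajectory}
By the Cauchy--Schwarz inequality, $|\tau(\phi)|^2\le\cI(\phi)\int|R|^2\phi$. In case (F), with $b=\sup_B|R|$, this gives
\begin{equation}\label{tauF}
|\tau(\phi)|^2\le b^2\rho\,\cI(\phi).
\end{equation}
In case (P) we put
\[
\cE(\phi)=\int U\phi,\qquad \cP(\phi)=\int(|\nabla U|^2-\Delta U+c_0)\phi ,
\]
where $c_0$ is so large that the last weight is comparable to $\jb R^{2p-2}$. Then
\begin{equation}\label{tauP}
|\tau|\le C\cE,\qquad \cE\le C(\rho+\cH),\qquad \cE^{2-2/p}\le C\rho^{1-2/p}\cP .
\end{equation}
These follow, in order, from \eqref{kramers}, from Jensen's inequality and $\int e^{U/2}\psi_\infty<\infty$, and from H\"older's inequality. Thus in both cases
\begin{equation}\label{tauG}
|\tau|^2\le 4C_1(\rho+\cH)\,\cI
\end{equation}
for a constant $C_1$. The functionals $\cH$, $\cI$ and $\cP$ are lower semicontinuous for narrow convergence.

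\begin{lem}\label{FP}
Let $A\in\cA$ and $0\le\phi_0\in L^1(B)$, with $\cH(\phi_0)<\infty$. The no-flux problem
\[
\partial_t\phi=\dv_R[-AR\phi+\nabla\phi+\phi\nabla U],\qquad\phi(0)=\phi_0,
\]
has a weak solution $\phi_A\ge0$ of constant mass $\rho$, such that $\phi_A(t)$ depends only on $\phi_0$ and $A|_{(0,t)}$. With $\tau_A=\tau(\phi_A)$, the following hold.
\begin{itemize}
\item[(a)] For $0\le t_0\le t\le T$,
\[
\cH(\phi_A(t))+\int_{t_0}^t\cI(\phi_A)\le\cH(\phi_A(t_0))+\int_{t_0}^tA:\tau_A .
\]
If $\|A\|\le L$, then $\|\tau_A\|_{L^2(0,T)}\le C_L(\rho+\cH(\phi_0))$.
\item[(b)] In case {\rm(P)}, $\ \cE(\phi_A(t))+\int_0^t(\cP(\phi_A)-c_0\rho)=\cE(\phi_0)+\int_0^tA:\tau_A$.
\item[(c)] Let $A^n\wto A$, and let $\phi_0^n\to\phi_0$ in $L^1$ with bounded entropy. In case {\rm(P)} assume also $U\phi_0^n\to U\phi_0$ in $L^1$. Then the corresponding solutions satisfy $\tau(\phi^n)\to\tau_A$ in $L^2(0,T)$. In case {\rm(F)}, $\phi^n\to\phi_A$ in $C([0,T];L^1)$. In case {\rm(P)}, $\phi^n(t)\to\phi_A(t)$ narrowly for each $t$, and $\cE(\phi^n)\to\cE(\phi_A)$ uniformly.
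\end{itemize}
\end{lem}

\begin{proof}[Proof in case {\rm(F)}]
Write $f=\phi/\psi_\infty$, $dm=\psi_\infty dR$ and $H^1_m=\{f\in H^1_{loc}(B):f,\nabla f\in L^2(m)\}$. Consider
\begin{equation}\label{var}
\langle\partial_tf,\varphi\rangle=\int\big[(fAR-\nabla f+F_1)\cdot\nabla\varphi+F_0\varphi\big]dm,\qquad\varphi\in H^1_m .
\end{equation}
Since $|AR|^2\le b^2|A|^2\in L^1(0,T)$, Galerkin's method and Gronwall's lemma give a unique solution in $C_tL^2(m)\cap L^2_tH^1_m$ for $f_0\in L^2(m)$. For $\|A\|\le L$ it satisfies
\begin{equation}\label{L2}
\sup_t\|f\|_{L^2(m)}\le C_L\big(\|f_0\|_{L^2(m)}+\|(F_0,F_1)\|_{L^2(dt\,dm)}\big).
\end{equation}
Our equation is \eqref{var} with $F_0=F_1=0$. Testing with $f_-$ and with $1$ shows that it preserves positivity and mass. The solution operator therefore extends to a positive contraction from $L^1(m)$ to $C_tL^1(m)$, which defines $\phi_A$.

For $f_0\in L^2(m)$, test with $\log(f+\kappa)$ and let $\kappa\to0$. This gives the inequality in (a), and then \eqref{tauF} gives
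\begin{equation}\label{fisher}
\int_{t_0}^{t}\cI(\phi_A)\le2\cH(\phi_A(t_0))-2\cH(\phi_A(t))+b^2\rho\int_{t_0}^t|A|^2 .
\end{equation}
For $\zeta\in C_c^\infty(B;[0,1])$, an integration by parts in the part of $\tau=\int\nabla f\,R^Tdm$ carrying $\zeta$ yields
\begin{equation}\label{cut}
|\tau(\phi')-\tau(\phi)|\le C_\zeta\|\phi'-\phi\|_{L^1}+b\int(1-\zeta)|\nabla(f'-f)|\,dm .
\end{equation}
The last integral is at most $m_\zeta^{1/2}(\cI(\phi)^{1/2}+\cI(\phi')^{1/2})$, where $m_\zeta=\int(1-\zeta)(\phi+\phi')$. Hence convergence in $C_tL^1$, together with a bound on $\int_0^T\cI$, implies convergence of the stress in $L^2(0,T)$.

For general $f_0$, the solutions with data $\min(f_0,j)$ increase to $f$, so their entropies converge at each time. The weak formulation, the inequality in (a) and \eqref{fisher} pass to the limit. The bound on $\tau_A$ follows from \eqref{tauF} and \eqref{fisher}.

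For (c) it remains to prove convergence in $C_tL^1$. By the contraction property we may take a single bounded $f_0$. Put $Z^n=A^n-A$ and $Y^n=\int_0^tZ^n$, so that $Y^n\to0$ uniformly. Choose a smooth $\tilde f$, compactly supported in $R\in B$, with $\sup_t\|f-\tilde f\|_{L^2(m)}\le\kappa$. There is a smooth matrix $k(t,R)$, compactly supported in $R$, such that
\[
\int\tilde f\,ZR\cdot\nabla\varphi\,dm=\int(Z:k)\varphi\,dm\qquad\text{for all matrices }Z.
\]
The function $f^n-f-Y^n:k$ solves \eqref{var} with matrix $A^n$, zero datum, and
\[
F_1=(f-\tilde f)Z^nR-\nabla(Y^n:k)+(Y^n:k)A^nR,\qquad F_0=-Y^n:\partial_tk .
\]
By \eqref{L2}, $\limsup_n\sup_t\|f^n-f\|_{L^2(m)}\le C\kappa$, and $\kappa$ is arbitrary.
\end{proof}

\begin{proof}[Proof in case {\rm(P)}]
Let $\phi_A(t)$ be the law of the solution of
\[
dR_t=(AR_t-\nabla U(R_t))\,dt+\sqrt2\,dW_t ,
\]
where $R_0$ is distributed according to the finite measure $\phi_0\,dR$. Then $Y=R-\sqrt2W$ solves an ordinary differential equation. Since $\nabla^2U\ge-C$,
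\[
\tfrac d{dt}|Y|\le(|A|+C)|Y|+\sqrt2|A||W|+|\nabla U(\sqrt2W)| .
\]
For $\|A\|\le L$ we get $\sup_t\jb{R_t}\le C_L\Xi$, where $\Xi=\jb{R_0}+\sup_t|W_t|^{p-1}$. The integral of $\Xi^p$ is at most $C\cE(\phi_0)$. In particular $|\tau_A|\le C_L\cE(\phi_0)$. The law has a density by Girsanov's theorem, applied up to exit times from balls. It\^o's formula gives the weak formulation. Applied to $U$, with the same stopping times and with dominated and monotone convergence, it gives (b).

If $R'$ corresponds to $A'$ with $\|A'\|\le L$, and to the same $R_0$ and $W$, then
\[
\tfrac d{dt}|R'-R|\le(|A'|+C)|R'-R|+|A'-A||R| .
\]
The gradient of $R\mapsto\nabla U\,R^T$ is $O(\jb R^{p-1})$. Therefore
\begin{equation}\label{coupl}
|\tau_{A'}(t)-\tau_A(t)|\le C_L\,\cE(\phi_0)\int_0^t|A'-A| .
\end{equation}
If $A^n\wto A$, the paths converge uniformly for each $(R_0,W)$, by Ascoli's theorem and uniqueness. Dominated convergence gives (c) for a fixed datum. By linearity, changing the datum costs at most $C_L\int U|\phi_0^n-\phi_0|$.

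By (b), the drift $\mathbf b=AR-\nabla U$ belongs to $L^2(\phi_A\,dR\,dt)$. We use the classical entropy identity for $\partial_t\phi+\dv(\mathbf b\phi)=\Delta\phi$ with such a drift, bounded second moments and $\phi_0\log\phi_0\in L^1$. It states that $\nabla\sqrt\phi\in L^2_{t,R}$ and that $\int\phi\log\phi$ is absolutely continuous, with derivative $\int(\mathbf b\cdot\nabla\phi-|\nabla\phi|^2/\phi)$. It is obtained by convolution with a Gaussian, which does not increase $\int|\mathbf b\phi|^2/\phi$; cf.\ \cite[\S7.4]{BKRS}. Adding it to (b) gives (a).
\end{proof}

\subsection{Control of the stress tensor on short intervals}
In the rest of this section $\phi_0$ and $A$ are fixed. We write $Z=A'-A$ and $I_h=(t_0,t_0+h)$.

\begin{lem}\label{short}
Let $t_0\in[0,T)$ and $L,\alpha>0$. For all sufficiently small $h$,
\[
\|\tau_{A'}-\tau_A\|_{L^2(I_h)}\le\alpha\|Z\|_{L^2(I_h)}
\]
for every $A'\in\cA$ such that $Z=0$ on $(0,t_0)$ and $\|Z\|_{L^2(I_h)}\le L$.
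\end{lem}

\begin{proof}
We may assume that $Z=0$ outside $I_h$. In case (P) the claim follows from \eqref{coupl}.

In case (F), write $\phi=\phi_A$, $\phi'=\phi_{A'}$ and $z=\|Z\|$, and suppose first that $f_0$ is bounded. For $\kappa>0$ put $y=f+f'+\kappa$ and $\theta=(f'-f)/y\in[-1,1]$. Test the equation of $f'-f$ with $2\theta$ and that of $y$ with $-\theta^2$. This is legitimate because $(f'-f)^2/y$ has bounded second derivatives in $f,f'\ge0$. We obtain
\[
\frac d{dt}\int y\theta^2dm=2\int\nabla\theta\cdot\big[\kappa\theta AR+(1-\theta)f'ZR-y\nabla\theta\big]dm .
\]
Since $0\le(1-\theta)f'\le y$, $\kappa\le y$ and $\theta(t_0)=0$, it follows that
\[
\sup_{I_h}\int y\theta^2dm+\int_{I_h}\!\int y|\nabla\theta|^2dm\le Cz^2+O(\kappa),
\]
where $C$ depends only on $b$ and on an upper bound for $\rho$. We also have $\nabla(f'-f)=y\nabla\theta+\theta\nabla y$ and
\[
\int\frac{|\nabla y|^2}{y}dm\le\cI(\phi)+\cI(\phi'),\qquad
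\frac{\|\phi'-\phi\|_{L^1}^2}{2\rho+\kappa}\le\int y\theta^2dm\le\|\phi'-\phi\|_{L^1}.
\]
Insert these in \eqref{cut}, use the Cauchy--Schwarz inequality and \eqref{fisher}, and let $\kappa\to0$. This gives
\begin{equation}\label{lip}
\|\tau_{A'}-\tau_A\|_{L^2(I_h)}\le C\Big(C_\zeta h^{1/2}+\sup_{I_h}m_\zeta^{1/2}\Big)z+C\min(z,\omega^{1/2})\,\Gamma^{1/2},
\end{equation}
where $\omega=\sup_{I_h}\|\phi'-\phi\|_{L^1}$ and
\[
\Gamma=4\cH(\phi(t_0))-2\cH(\phi(t_0+h))-2\cH(\phi'(t_0+h))+b^2\rho\int_{I_h}(|A|^2+|A'|^2).
\]
Each quantity in \eqref{lip} converges under the approximation of $f_0$ by $\min(f_0,j)$. So \eqref{lip} holds for all data of finite entropy.

Now take any sequence $h\to0$ and corresponding $Z$ with $z\le L$. Then $Z\wto0$, so $\omega\to0$ by Lemma \ref{FP}(c). Hence $\phi(t_0+h)$ and $\phi'(t_0+h)$ tend to $\phi(t_0)$ in $L^1$, and lower semicontinuity of $\cH$ gives $\Gamma\le o(1)+Cz^2$. The last term of \eqref{lip} is therefore $o(1)z$. Finally, $\sup_{I_h}m_\zeta$ tends to $2\int(1-\zeta)\phi(t_0)$, which is arbitrarily small for a suitable $\zeta$.
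\end{proof}

\subsection{A rigidity property}

\begin{prop}\label{rigid}
Let $\mu$ be a probability measure on $\cA$, with expectation $\E$ in the variable $A'$, and set
\[
\Lambda(t)=\int_0^t\big(\nu|Z|^2+Z:(\tau_{A'}-\tau_A)\big).
\]
If $\E|\Lambda(t)|\le C$ and $\E\Lambda(t)\le0$ for a.e.\ $t\in(0,T)$, then $\mu=\delta_A$.
\end{prop}

\begin{proof}
Let $t_0$ be the largest time such that $Z=0$ on $(0,t_0)$ almost surely, and suppose that $t_0<T$. Put $w(t)=\exp(-C_1\int_{t_0}^t|A|^2)$ and $Y=\rho+\cH(\phi_{A'})$. The value $Y_0=Y(t_0)$ does not depend on $A'$. By \eqref{tauG}, $|A:\tau_{A'}|\le\cI(\phi_{A'})+C_1|A|^2Y$. Hence Lemma \ref{FP}(a) gives
\[
\int_{t_0}^tZ:\tau_{A'}\ge Y(t)-Y_0-C_1\int_{t_0}^t|A|^2Y .
\]
Integrate this against the probability measure $-w'\,dt+w(t_0+h)\delta_{t_0+h}$ on $\overline{I_h}$. The integrals containing $Y$ cancel, and we get
\begin{equation}\label{passive}
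\int_{I_h}w\,Z:\tau_{A'}\ge (wY)(t_0+h)-Y_0\ge-Y_0 .
\end{equation}

Take $h$ so small that $w\ge1/2$ on $I_h$, and let $z=\|Z\|_{L^2(I_h)}$. We claim that, for all small $h$, almost surely
\begin{equation}\label{coer}
\int_{I_h}w\,d\Lambda\ge\frac\nu4z^2 .
\end{equation}
By \eqref{passive} the left side is at least $\frac\nu2z^2-Y_0-z\|\tau_A\|_{L^2(0,T)}$. This proves \eqref{coer} for $z\ge L$, with $L$ independent of $h$ and $A'$. For $z\le L$ we apply Lemma \ref{short} with $\alpha=\nu/4$.

The left side of \eqref{coer} equals $(w\Lambda)(t_0+h)-\int_{I_h}w'\Lambda$. Since $w'\le0$, its expectation is nonpositive for a.e.\ $h$. So $Z=0$ on $I_h$ almost surely, which contradicts the choice of $t_0$.
\end{proof}

\section{A priori estimates}\label{apr}

\subsection{Admissible solutions}
Let $J_\eps$ be convolution in $x$ with an even, nonnegative, compactly supported mollifier at scale $\eps$, and let $J_0$ be the identity.

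\begin{defi}\label{adm}
Let $u\in C_w([0,T];L^2_\sigma)\cap L^2(0,T;V)$, let $X$ be the flow of $v=J_\eps u$ on $\X$, and let $A_a(t)=\nabla v(t,X(t,a))$. The pair $(u,\psi)$ is $\eps$-admissible if the following conditions hold, with $\tau=\tau(\psi)$.
\begin{itemize}
\item[(i)] For a.e.\ $a$, $\psi(t,X(t,a),\cdot)$ is the solution $\phi_{A_a}(t)$ of Lemma \ref{FP} with datum $\psi_0(a,\cdot)$.
\item[(ii)] $u(0)=u_0$ and, weakly in $\Omega$,
\[
\partial_tu+\dv(u\otimes v)-\nu\Delta u+\nabla\pi=\dv(J_\eps\tau+g).
\]
\item[(iii)] Inequality \eqref{free} holds, with integrals over $\X$.
\item[(iv)] In case (P), $\cP(\psi)$ is integrable and, for $0\le\chi\in C_c^\infty([0,T)\times\T^D)$,
\begin{multline*}
\iint\chi\big(\nu|\nabla u|^2+\cP(\psi)-c_0\rho+g:\nabla u\big)\le\int\chi(0)e_0+\iint e\,(\partial_t\chi+v\cdot\nabla\chi)\\
-\iint(\nu\nabla u+g-\pi\Id):(u\otimes\nabla\chi)-\iint\tau:C_\eps u .
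\end{multline*}
Here $e=\frac12|u|^2+\cE(\psi)$, $e_0=\frac12|u_0|^2+\cE(\psi_0)$, $\pi=\Delta^{-1}\dv\dv(J_\eps\tau+g-u\otimes v)$ and $C_\eps u=\nabla J_\eps(\chi u)-\chi\nabla J_\eps u$.
\end{itemize}
\end{defi}

The bounds below show that all terms in (iv) are integrable. By (i), $\rho(t)=\rho_0\circ X(t)^{-1}$.

A $0$-admissible pair is a weak solution. Indeed, $\psi$ vanishes outside $\Omega$. To obtain \eqref{weakFP}, test the equation of $\phi_{A_a}$ with $\varphi(t,X(t,a),R)$, which is absolutely continuous in $t$, and integrate in $a$. This is allowed because $\rho(1+|u|+|\nabla u|)+(\rho\,\cI(\psi))^{1/2}$ is locally integrable.

\subsection{Uniform bounds}\label{bounds}
Consider the sequence of Theorem \ref{comp}, and write $\tau^n=\tau(\psi^n)$ and $J_n=J_{\eps_n}$. By \eqref{free}, $u^n$ is bounded in $L^\infty L^2\cap L^2H^1$, $\cH(\psi^n)$ in $L^\infty L^1$, and $\cI(\psi^n)$ in $L^1$.

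In case (F), \eqref{tauF} bounds $\tau^n$ in $L^2(0,T;L^{4/3}+L^2)$.

In case (P), (iv) with $\chi=\chi(t)$ bounds $\cP(\psi^n)$ in $L^1$. By \eqref{tauP}, $E^n=\cE(\psi^n)$ and $\tau^n$ are bounded in $L^\infty L^1\cap L^{2-2/p}_{t,x}$. We fix exponents
\begin{equation}\label{expo}
D<q<\min(p,4),\qquad\frac1s=\frac12+\frac1q,\qquad\frac1{s'}=\frac12-\frac1q .
\end{equation}
Then $1<s<2$ and $s'>4$. Because $q>D$, the embedding $H^1\subset L^{s'}$ is compact. H\"older's inequality gives
\begin{equation}\label{hold}
\|E\|_{L^s}\le\|E\|_{L^1}^{1/q}\|E^{1-1/q}\|_{L^2},\qquad
\||u|^2\|_{L^s}\le\|u\|_{L^2}\|u\|_{L^q}.
\end{equation}
So $e^n$, $\tau^n$, $u^n\otimes v^n$ and $\pi^n$ are bounded in $L^2L^s$.

In both cases $\frac d{dt}\int u^n\cdot\varphi$ is bounded in $L^2(0,T)$ for each divergence free test field $\varphi$. After extraction, $u^n(t)\wto u(t)$ for every $t$. For fixed $\delta$ we then have $J_\delta u^n\to J_\delta u$ in $L^2_{loc}$, while $\|u^n-J_\delta u^n\|_{L^2_{t,x}}\le C\delta$. Hence $u^n$ and $v^n$ converge to $u$ in $L^2_{loc}([0,T]\times\X)$, and in $L^2L^{s'}$ in case (P). If $\bar\tau$ is a weak limit of $\tau^n$, then
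\begin{equation}\label{limNS}
\partial_tu+\dv(u\otimes u)-\nu\Delta u+\nabla\pi=\dv(\bar\tau+g).
\end{equation}

\section{Weak compactness}\label{weak}

We prove Theorem \ref{comp}. Subsequences are not relabelled, and a bar denotes a weak limit.

\subsection{The Young measure of the histories}
Let $X^n$ and $X$ be the flows of $v^n$ and $u$, and let $A_a^n$ and $A_a$ be the corresponding histories. We may assume that, for a.e.\ $a$, $X^n(\cdot,a)\to X(\cdot,a)$ uniformly and $\psi_0^n(a)\to\psi_0(a)$ in the sense required by Lemma \ref{FP}(c). Let $\mu_a$ be the Young measure of $A^n_a$. Under $\E_a$, the symbols $\phi_{A'}$ and $\tau_{A'}$ refer to the datum $\psi_0(a)$, and $Z=A'-A_a$.

We identify limit functions of $(t,x)$ and of $(t,a)$ through $x=X(t,a)$. By (Y1), $\E_a\|A'\|^2$ is integrable. By (Y2), Lemma \ref{FP}(c) and \eqref{flow},
\begin{equation}\label{means}
\nabla u=\E_aA',\qquad \overline{\beta(\tau^n)}=\E_a\beta(\tau_{A'})\quad\text{for every Lipschitz function }\beta .
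\end{equation}
In particular $\E_aZ=0$ and $\bar\tau=\E_a\tau_{A'}$. In case (P), we have likewise $\bar E=\E_a\cE(\phi_{A'})$.

In the next two subsections we verify the hypotheses of Proposition \ref{rigid} for a.e.\ $a\in\Omega$.

\subsection{The Stokes operator: case (F)}
Let $Q'\Subset Q\Subset(0,T)\times\Omega$ be cubes, and fix $1<r<\min(4/3,1+2/D)$. Put $Z^n=\nabla(v^n-u)$ and $\Sigma^n=\tau^n-\bar\tau$. Apply $J_n$ to (ii) and subtract \eqref{limNS}. We find that $v^n-u$ solves the Stokes system in $Q$ with force $\dv(J_n^2\Sigma^n+h^n)$, where
\[
h^n=(J_n^2\bar\tau-\bar\tau)+(J_ng^n-g)-\big(J_n(u^n\otimes v^n)-u\otimes u\big).
\]
Since $u^n$ is bounded in $L^{2+4/D}_{t,x}$, we have $h^n\to0$ in $L^r(Q)$.

\emph{Step 1: reduction to a multiplier.} Regard $Q$ as a space-time torus. For a matrix field $S$ let $\cK S=\nabla y$, where $y$ is the periodic solution, with zero spatial mean, of the Stokes system with force $\dv S$. The symbol of $\cK$ vanishes for $\xi=0$, and otherwise equals
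\[
-\frac{|\xi|^2}{i\omega+\nu|\xi|^2}\,\Pi(\xi),
\]
where $\Pi(\xi)$ is the orthogonal projection onto $\{z\otimes\xi:z\cdot\xi=0\}$. By the Marcinkiewicz multiplier theorem, the operators
\[
\cQ_n=\Id+2\nu\cK J_n^2
\]
are uniformly bounded on each $L^l(Q)$, $1<l<\infty$. Their symbols have the form $1-2\lambda\Pi$ with $|\lambda-\frac12|\le\frac12$, because the symbol of $J_n^2$ lies in $[0,1]$. Hence $\cQ_n$ is a contraction of $L^2(Q)$.

Let $y^n$ be the periodic solution for $S=J_n^2\Sigma^n+h^n$, with $\Sigma^n$ and $h^n$ extended periodically. By the Aubin--Lions lemma, $y^n\to0$ in $L^r$. On each compact subset of $Q$ and for $n$ large, the curl of $w^n=v^n-u-y^n$ solves the heat equation. It tends weakly to zero in $L^r$, hence locally uniformly. Since $\dv w^n=0$ and $w^n\to0$ in $L^r$, interior elliptic estimates give $\nabla w^n\to0$ in $L^r(Q')$. Thus
\begin{equation}\label{mult}
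2\nu Z^n+\Sigma^n-\cQ_n\Sigma^n\to0\quad\text{in }L^r(Q').
\end{equation}

\emph{Step 2: localization.} If $S^n\wto0$ weakly-$*$ in $L^\infty(Q)$ and $\chi\in L^\infty(Q)$, then
\begin{equation}\label{comm}
\chi\cQ_nS^n-\cQ_n(\chi S^n)\to0\quad\text{in }L^2(Q).
\end{equation}
This is a version of Tartar's commutation lemma \cite{Tar}. A fixed shift of the frequency changes the symbol of $\cK$ by a quantity that tends to zero at infinity, and it changes the symbol of $J_n^2$ by $O(\eps_n)$. Each Fourier coefficient of $S^n$ tends to zero. This proves \eqref{comm} for trigonometric polynomials $\chi$, and approximation of $\chi$ in $L^4$ gives the general case.

\emph{Step 3: the inequality.} Let $\beta_k$ be the projection onto the ball of radius $k$, and put $S^{n,k}=\beta_k(\tau^n)-\overline{\beta_k(\tau^n)}$. As $r<4/3$, $\sup_n\|\Sigma^n-S^{n,k}\|_{L^r(Q)}\to0$ when $k\to\infty$. For a measurable set $O\subset Q'$, \eqref{mult} and \eqref{comm} give
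\[
1_O(2\nu Z^n+\Sigma^n)=\cQ_n(1_OS^{n,k})+\gamma^{n,k},\qquad\lim_k\limsup_n\|\gamma^{n,k}\|_{L^1}=0 .
\]
The functions $H_l(z)=\min_y(|y|^2+l|z-y|)$ are convex and $l$-Lipschitz, and they increase to $|z|^2$ as $l\to\infty$. We use the contraction property, \eqref{means}, and the fact that the $1$-Lipschitz map $\beta_k$ does not increase variance. This gives
\[
\limsup_n\int_OH_l(2\nu Z^n+\Sigma^n)\le\limsup_k\lim_n\int_O|S^{n,k}|^2\le\int_O\E_a|\tau_{A'}-\bar\tau|^2 .
\]
On the left, substitute $x=X^n(t,a)$. By \eqref{flow} and equi-integrability, the fixed functions $1_O$ and $1_O(2\nu\nabla u+\bar\tau)$ may be composed with $X$ instead of $X^n$, up to an error $o(1)$. Then (Y1) applies, by convexity of $H_l$ and Lemma \ref{FP}(c). Let $l\to\infty$. Since $O$ and $Q'$ are arbitrary,
\[
\E_a|2\nu Z+\tau_{A'}-\bar\tau|^2\le\E_a|\tau_{A'}-\bar\tau|^2\quad\text{a.e.\ in }(0,T)\times\Omega .
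\]
By \eqref{tauF} and \eqref{fisher}, $\E_a\|\tau_{A'}\|^2_{L^2(0,T)}$ is finite for a.e.\ $a$. We expand the square and use $\E_aZ=0$ to obtain
\[
\E_a\big(\nu|Z|^2+Z:(\tau_{A'}-\tau_{A_a})\big)\le0 .
\]
Thus $\E_a\Lambda(t)\le0$. The Cauchy--Schwarz inequality gives $\E_a|\Lambda(t)|\le C(a)$.

\subsection{The energy along the characteristics: case (P)}
Now $\bar\tau:\nabla u$ is not known to be integrable, so \eqref{limNS} cannot be tested with $u$. We renormalize the local energy inequality instead.

\emph{Step 1: the limit inequality.} For $\eps>0$ the kernel of $C_\eps$ is $(\chi(y)-\chi(x))\nabla J_\eps(x-y)$. So $C_\eps$ is uniformly bounded on $L^{s'}$, and $C_{\eps_n}u^n\to u\otimes\nabla\chi$ in $L^2L^{s'}$. By Section \ref{bounds}, each flux in (iv) is the product of a weakly convergent sequence in $L^2L^s$ and a strongly convergent sequence in $L^2L^{s'}$. For the dissipation we use $\int\chi|\nabla v^n|^2\le\int(J_n\chi)|\nabla u^n|^2$ and (Y1). Set
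\[
\bar e=\tfrac12|u|^2+\bar E,\qquad \sigma=\nu\nabla u+g+\bar\tau-\pi\Id,\qquad
d=\E_a\big(\nu|A'|^2+\cP(\phi_{A'})\big)-c_0\rho\in L^1 .
\]
We obtain, with initial data $e_0$ and $u_0$,
\begin{equation}\label{lei}
\partial_t\bar e+\dv(\bar e\,u-\sigma^Tu)\le-d-g:\nabla u,\qquad \partial_tu+\dv(u\otimes u-\sigma)=0 .
\end{equation}
Moreover $|\bar\tau|\le C\bar E$ and $\bar E\in L^{2-2/p}_{t,x}$.

\emph{Step 2: mollification.} Extend all functions periodically. Let $\eta(z)=c\jb z^{-D-3/2}$ have integral one, and let $\eta_\delta=\delta^{-D}\eta(\cdot/\delta)$ for $0<\delta\le1$. The slow decay of $\eta$ will let us control the nonlocal part of the pressure. Put $u_\delta=\eta_\delta*u$ and, for fixed $(t,x)$,
\begin{gather*}
\tilde u(y)=u(y)-u_\delta(x),\qquad\tilde e(y)=\tfrac12|\tilde u(y)|^2+\bar E(y),\\
e_\delta(x)=\int\eta_\delta(x-y)\tilde e(y)\,dy=\eta_\delta*\bar e-\tfrac12|u_\delta|^2 .
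\end{gather*}
Mollify \eqref{lei} and subtract $u_\delta$ times the second relation from the first. Using
\begin{equation}\label{zero}
\int\tilde u(y)\cdot\nabla\eta_\delta(x-y)\,dy=0,
\end{equation}
we find
\begin{equation}\label{moll}
\begin{gathered}
(\partial_t+u_\delta\cdot\nabla)e_\delta\le\cF_\delta-\eta_\delta*(d+g:\nabla u),\\
\cF_\delta(t,x)=\int(\sigma-\tilde e\,\Id)(y):\big(\tilde u(y)\otimes\nabla\eta_\delta(x-y)\big)\,dy .
\end{gathered}
\end{equation}

\begin{lem}\label{flux}
As $\delta\to0$, $\cF_\delta\to\sigma:\nabla u$ almost everywhere. For each $L$, the functions $1_{\{e_\delta\le L\}}|\cF_\delta|$ are bounded by a single function in $L^1((0,T)\times\T^D)$.
\end{lem}

\begin{proof}
For $j\ge0$ let $r_j=2^j\delta$, and let $\|\cdot\|_{l,j}$ be the $L^l$ norm for the normalized measure on $\{|y-x|<r_j\}$. By the form of $\eta$,
\begin{equation}\label{dyad}
\|F\|_{1,j}\le C2^{3j/2}\,\eta_\delta*|F|(x),\qquad
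|\nabla\eta_\delta|*|F|(x)\le C\sum_j2^{-3j/2}r_j^{-1}\|F\|_{1,j}.
\end{equation}
Let $\cM$ be the maximal operator in $x$. Choose $1<l<2$ such that $W^{1,l}\subset L^{s'}$ locally, and set $G=(\cM|\nabla u|^l)^{1/l}\in L^2_{t,x}$. By the Sobolev--Poincar\'e inequality and periodicity, the mean $\bar u_j$ of $u$ on the $j$th ball satisfies
\[
\|u-\bar u_j\|_{s',j}+|\bar u_j-\bar u_0|\le C\min(r_j,1)G .
\]
Hence $|u_\delta(x)-\bar u_0|\le C\sum_j2^{-3j/2}r_jG\le C\delta G$, and
\begin{equation}\label{util}
\|\tilde u\|_{s',j}\le C\min(r_j,1)\,G(t,x).
\end{equation}

Let $N=G+(\cM\bar E^{2-2/q})^{1/2}$. Since $q<p$, the maximal theorem gives $N\in L^2_{t,x}$. Suppose that $e_\delta(t,x)\le L$, so that $\|\tilde e\|_{1,j}\le CL2^{3j/2}$. Apply \eqref{hold} on the $j$th ball to $\bar E$ and $\tilde u$. As $2<q<s'$, we get
\begin{equation}\label{etil}
\|\tilde e\|_{s,j}+\|\bar\tau\|_{s,j}\le C_L2^{3j/4}N(t,x).
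\end{equation}

Write $\pi=\pi_g+\pi_1$ with $\pi_g=\Delta^{-1}\dv\dv g\in L^2_{t,x}$. As $\dv u=0$, we have $\Delta\pi_1=\dv\dv S$ in the variable $y$, where $S=\bar\tau-\tilde u\otimes\tilde u$ and $|S|\le C\tilde e$. The usual local pressure estimate reads
\[
\inf_{c\in\R}\|\pi_1-c\|_{s,j}\le C\sum_{i>j}2^{j-i}\|S\|_{s,i}.
\]
To obtain it, apply the Calder\'on--Zygmund theorem to the part of $S$ in the ball of radius $r_{j+1}$. For the remaining part, subtract from the kernel its value at $y=x$, which gains the factor $r_j/r_i$ on the $i$th annulus. The function so defined differs from $\pi_1$ by a harmonic function with bounded mean oscillation on large balls, hence by a constant.

By \eqref{etil} the sum is at most $C_L2^{3j/4}N$. Telescoping gives $\|\pi_1-c\|_{s,j}\le C_L2^{3j/4}N$ for all $j$, with one constant $c$. This constant does not contribute to $\cF_\delta$, by \eqref{zero}. The remaining part of $\sigma$ is controlled by
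\[
N'=\big(\cM|\nu\nabla u+g-\pi_g\Id|^s\big)^{1/s},
\]
which belongs to $L^2_{t,x}$ because $s<2$. By \eqref{dyad}, \eqref{util} and \eqref{etil},
\[
1_{\{e_\delta\le L\}}|\cF_\delta|\le C_L\sum_j2^{-3j/4}\,G\,(N+N')\le C_L\,G\,(N+N')\in L^1 .
\]

For the pointwise limit, note that a.e.\ $(t,x)$ has the following properties. The functions $G$ and $\cM(|\sigma|+\bar E)^s$ are finite there, $x$ is an $L^s$ Lebesgue point of $\sigma(t)$ and $\bar E(t)$, and $u(t)$ is differentiable at $x$ in the $L^{s'}$ sense. At such a point the cubic term in $\cF_\delta$ is at most $CG^3\sum_j2^{-3j/2}\min(r_j,1)^2$, which tends to zero. In the other terms the $j$th annulus contributes $O(2^{-3j/2})$, uniformly in $\delta$.

Since $\eta$ is even and has a finite first moment, $u_\delta(x)-u(x)=o(\delta)$. Hence $\delta^{-1}\tilde u(x+\delta z)\to\nabla u(x)z$ in $L^{s'}_{loc}$. Using $\int z_k\partial_j\eta=-\delta_{jk}$, we conclude that
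\[
\cF_\delta\to(\sigma-\bar E\,\Id):\nabla u=\sigma:\nabla u .\qedhere
\]
\end{proof}

\emph{Step 3: renormalization.} For an integer $L\ge1$, let $\theta_L\in C^1([0,\infty))$ be concave and nondecreasing, equal to the identity on $[0,L]$ and constant on $[2L,\infty)$. The flow $X_\delta$ of $u_\delta$ is bi-Lipschitz and measure preserving. Let $k_\delta$ be the right side of the inequality in \eqref{moll}. Then $e_\delta\circ X_\delta-\int_0^tk_\delta\circ X_\delta$ is essentially nonincreasing in $t$, and it is bounded above by $e_{\delta,0}=\eta_\delta*e_0-\frac12|\eta_\delta*u_0|^2$. The chain rule in $BV(0,T)$ gives, for a.e.\ $(t,a)$,
\[
\theta_L(e_\delta)\circ X_\delta\le\theta_L(e_{\delta,0})+\int_0^t\big(\theta_L'(e_\delta)k_\delta\big)\circ X_\delta .
\]
As $\delta\to0$, we have $e_\delta\to\bar E$ and $e_{\delta,0}\to\cE(\psi_0)$ in $L^1$. By Lemma \ref{flux}, $\theta'_L(e_\delta)k_\delta$ also converges in $L^1$. Using \eqref{flow}, we obtain for a.e.\ $a$, all $L$ and a.e.\ $t$
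\[
\theta_L(\bar E(t))\le\theta_L(\cE(\psi_0))+\int_0^t\theta'_L(\bar E)\big(\nu|A_a|^2+A_a:\bar\tau-d\big).
\]
Now $-d\le c_0\rho$, $|\bar\tau|\le C\bar E$ and $z\theta_L'(z)\le\theta_L(z)$. By Gronwall's lemma, $\theta_L(\bar E)\le C(a)$ uniformly in $L$. So $\bar E\le C(a)$, and taking $L$ large we get
\[
\bar E(t)-\cE(\psi_0)+\int_0^td\le\int_0^t\big(\nu|A_a|^2+A_a:\bar\tau\big).
\]

By Lemma \ref{FP}(b), the left side equals $\E_a\int_0^t(\nu|A'|^2+A':\tau_{A'})$. In view of \eqref{means}, the inequality says exactly that $\E_a\Lambda(t)\le0$. The same identity and the bound on $\bar E$ show that $\E_a|\int_0^tA':\tau_{A'}|$ and $\E_a\int_0^T|A_a||\tau_{A'}|$ are at most $C(a)$. Hence $\E_a|\Lambda(t)|\le C(a)$ for a.e.\ $t$.

\subsection{End of the proof of Theorem \ref{comp}}
By Proposition \ref{rigid}, $\mu_a=\delta_{A_a}$ for a.e.\ $a\in\Omega$. The labels outside $\Omega$ carry no polymers. Define $\psi$ from $u$ by (i). Then \eqref{means} becomes $\overline{\beta(\tau^n)}=\beta(\tau(\psi))$ for all Lipschitz $\beta$, and hence $\tau^n\to\tau(\psi)$ strongly in $L^1_{loc}$. Thus \eqref{limNS} is (ii) with $\eps=0$.

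Applying (Y2) to smooth moments of $\phi_{A'}$ gives $\psi^n\to\psi$ in distributions. Inequality \eqref{free} passes to the limit at every $t$, by (Y1), Lemma \ref{FP}(c) and the weak convergence of $u^n(t)$. In case (P), \eqref{lei} is now (iv). \qed

\section{Approximate system}\label{app}

\begin{prop}\label{exist}
For the data of Theorem \ref{main} and any $\eps,T>0$, there is an $\eps$-admissible solution on $[0,T]$.
\end{prop}

\begin{proof}
For $w\in L^\infty(0,T;L^2_\sigma)$, the field $J_\eps w$ is bounded together with all its $x$-derivatives. Define $\psi[w]$ by (i), and let $\tau[w]$ be its stress. For a test field $\varphi$ put
\[
\ell_\varphi[w](t)=\int\tau[w]:\nabla J_\eps\varphi\,dx=\int\tau_{A_a}(t):\nabla J_\eps\varphi(X(t,a))\,da .
\]
If $w$ stays in a bounded set, only a bounded set of labels contributes, and Lemma \ref{FP}(a) bounds $\ell_\varphi[w]$ in $L^2(0,T)$. Suppose in addition that $w^k(t)\wto w(t)$ for all $t$. Then the flows converge, and so do the histories for each $a$. Lemma \ref{FP}(c) and dominated convergence give
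\begin{equation}\label{cont}
\ell_\varphi[w^k]\to\ell_\varphi[w]\quad\text{in }L^2(0,T).
\end{equation}
Lemma \ref{FP}(a) also gives
\begin{equation}\label{work}
\int\cH(\psi[w](t))+\int_0^t\!\!\int\cI(\psi[w])\le\int\cH(\psi_0)+\int_0^t\!\!\int\tau[w]:\nabla J_\eps w .
\end{equation}

Let $(\varphi_j)$ be $L^2$-orthonormal divergence free test fields whose span is dense in $V$, and let $V_k$ be the span of the first $k$ of them. Define a map $\mathcal T$ on $C([0,T];V_k)$ by
\[
(\mathcal Tw(t),\varphi_j)=(u_0,\varphi_j)+\int_0^t\Big[(w\otimes J_\eps w-\nu\nabla w-g,\nabla\varphi_j)-\ell_{\varphi_j}[w]\Big],\qquad j\le k .
\]
It is continuous by \eqref{cont} and compact by Ascoli's theorem. If $w=\lambda\mathcal Tw$ with $0\le\lambda\le1$, the energy identity and \eqref{work} yield
\[
\|w(t)\|_{L^2}^2\le\|u_0\|^2_{L^2}+2\int\cH(\psi_0)+\frac1{2\nu}\|g\|^2_{L^2((0,T)\times\Omega)} .
\]
By Schaefer's theorem $\mathcal T$ has a fixed point $u^k$, and it satisfies \eqref{free}. A subsequence converges weakly in $L^2V$, and weakly in $L^2$ at each time, to some $u$. By \eqref{cont} and Fatou's lemma, $(u,\psi[u])$ satisfies (i)--(iii).

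In case (P), $J_\eps\tau$, $u\otimes v$ and $\pi$ are square integrable. So $\partial_tu\in L^2H^{-1}$, and (ii) can be tested with $\chi u$. Since $\nabla v$ is bounded, Lemma \ref{FP}(b) shows that $\cP(\psi)$ is integrable and that
\[
\partial_t\cE(\psi)+\dv(v\,\cE(\psi))+\cP(\psi)-c_0\rho=\nabla v:\tau .
\]
The sum of the two relations is (iv), with equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{exist} with $\eps=1/n$, $T=n$ and fixed data. Theorem \ref{comp} and a diagonal extraction give a pair that is $0$-admissible on every interval $[0,T]$.
\end{proof}

\section{The Hookean case}\label{hk}

We prove Theorem \ref{hooke}. A patch of polymers of size $\delta$ is stretched into a filament whose tension does not vanish as $\delta\to0$.

Choose $\Psi\in C_c^\infty(\{|y|<3\})$ equal to $y_1y_2$ for $|y|\le2$. Choose $0\le\vartheta\in C_c^\infty(-1,1)$ with integral one, and let $\Theta$ be a primitive of $\vartheta$. Put $r=\delta+t^2$ and $\ell=\delta^2/r\le r$. We take $T$ and $\delta$ so small that the disc $|x|\le3r$ lies in a period cell. Define
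\[
u^\delta=(\partial_2,-\partial_1)\big(r\dot r\,\Psi(x/r)\big),\qquad \rho^\delta=\vartheta(x_1/r)\,\vartheta(x_2/\ell).
\]
Near the support of $\rho^\delta$ we have $u^\delta=(\dot r/r)(x_1,-x_2)$, so $\rho^\delta$ is transported by $u^\delta$. Let $\psi^\delta$ be $\rho^\delta$ times the centred Gaussian density in $R$ with covariance $\operatorname{diag}(c_+,c_-)$, where
\[
\dot c_\pm=\pm2(\dot r/r)c_\pm-2(c_\pm-1),\qquad c_\pm(0)=1 .
\]
Then $\psi^\delta$ solves the Fokker--Planck equation, and $\tau^\delta=\rho^\delta\operatorname{diag}(c_+-1,c_--1)$. We have $0<c_-\le1\le c_+$, and
\[
\lambda:=\ell(c_+-1)=re^{-2t}\Big(1+2\delta^2\int_0^te^{2t'}r(t')^{-2}dt'\Big)-\ell .
\]
Thus $0\le\lambda\le Cr$, and $\lambda\to t^2e^{-2t}$ as $\delta\to0$. Since $\tau^\delta_{11}=\lambda\,\vartheta(x_1/r)\,\ell^{-1}\vartheta(x_2/\ell)$, we get in the sense of measures
\[
\tau^\delta\wto\tau^*=t^2e^{-2t}\,\vartheta(x_1/t^2)\,\delta_{\{x_2=0\}}\operatorname{diag}(1,0) .
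\]

Define a matrix $G^\delta$ by $G^\delta_{21}=0$, $G^\delta_{22}=\tau^\delta_{22}$ and
\[
G^\delta_{11}=\frac\lambda r\,\vartheta\Big(\frac{x_1}r\Big)\vartheta\Big(\frac{x_2}r\Big),\qquad
G^\delta_{12}=\frac\lambda r\,\vartheta'\Big(\frac{x_1}r\Big)\Big[\Theta\Big(\frac{x_2}\ell\Big)-\Theta\Big(\frac{x_2}r\Big)\Big].
\]
It is supported in $|x|\le2r$, and $\dv G^\delta=\dv\tau^\delta$. Hence $(u^\delta,\psi^\delta)$ is a smooth solution of \eqref{sys} with $\pi=0$ and
\[
g^\delta=\partial_t\big(r\dot r\,\Psi(x/r)\big)\begin{pmatrix}0&1\\-1&0\end{pmatrix}+u^\delta\otimes u^\delta-G^\delta-\nu\nabla u^\delta .
\]
The first three terms are uniformly bounded and converge a.e. The gradient $\nabla u^\delta(t)$ converges in $L^2(\T^2)$ for each $t>0$, and its norm is a constant multiple of $t$. So $g^\delta$ converges strongly in $L^2_{t,x}$ to some $g$, and $u^\delta$ converges in $L^2H^1$ to some $u$.

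The initial data are $u_0^\delta=0$ and $\psi_0^\delta=\vartheta(x_1/\delta)\vartheta(x_2/\delta)\psi_\infty$. They have bounded density and zero entropy, and $U\psi_0^\delta\to0$ in $L^1$. The total mass is $\delta^2$, so $\psi^\delta\to0$ in $L^1$. However, $u$ solves the momentum equation with force $\dv(g+\tau^*)$. The field $\dv\tau^*=(\partial_1\tau^*_{11},0)$ has nonzero curl, so it is not a gradient. Therefore the limit $(u,0)$ does not solve \eqref{sys}. \qed

\section{Conclusion}

Finite free energy is enough for global existence with finitely extensible springs, and with polynomial springs of growth $p>D$ on $\T^2$ and $\T^3$, under the stated conditions on $\rho_0$. The following questions are left open.

\begin{itemize}
\item \emph{Hookean springs.} By Theorem \ref{hooke}, existence cannot be deduced from a compactness statement as general as Theorem \ref{comp}. Our example uses a force and a polymer density that vanishes in the limit. It does not exclude compactness when $g=0$, when $\rho_0=1$, or for a particular approximation.

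\item \emph{The range $2<p\le3$ in dimension three.} The stress is still equi-integrable, and Proposition \ref{rigid} still holds. What is missing is the convergence of the energy flux, which we use to prove \eqref{key}.

\item \emph{Boundaries in case {\rm(P)}.} Our control of the pressure uses the periodic setting.
\end{itemize}

\end{document}
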